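\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{cla}{Claim}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\EL}{E}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\tr}{tr}

\newcommand{\IZ}{\mathbb Z}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\IR}{\mathbb R}
\newcommand{\IC}{\mathbb C}
\newcommand{\IH}{\mathbb H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\gap}{\par\vspace{4mm}}

\title[A hyperbolic group not linear over any number field]{A linear hyperbolic group which is not linear over any number field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a word hyperbolic group with a faithful finite-dimensional complex representation. Must $G$ have a faithful representation over a number field? We show that it need not. For every $d$ we construct a torsion-free hyperbolic group which is linear over $\IR$, but has no faithful representation, in any dimension, over a field of transcendence degree less than $d$ over $\IQ$.
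\end{abstract}

\maketitle

\gap
Let $G$ be a word hyperbolic group, and suppose that $G$ embeds in $\GL_n(\IC)$. Does $G$ embed in $\GL_m(\overline{\IQ})$ for some $m$? By restriction of scalars, this amounts to asking for linearity over $\IQ$. Arbitrary finitely generated linear groups can fail to be linear over $\IQ$ because of solvable subgroups such as $\IZ\wr\IZ$, but the solvable subgroups of a hyperbolic group are virtually cyclic. The answer is positive for cubulated hyperbolic groups \cite{Ag,HW}. It is also positive for torsion-free groups with an Anosov representation, since these representations are faithful and form an open set \cite{GW}. Nonlinear hyperbolic groups were found in \cite{MK,CST,TT}, and \cite{TT,DT} contain linear ones which are not discrete in any simple Lie group of rank one. To our knowledge the question above has remained open. We give a counterexample, and show that no bound on the transcendence degree is possible.

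\gap
The example is an amalgam of two kinds of groups. The first kind is arithmetic. Put $K=\IQ(\sqrt5)$ and $\varphi=(1+\sqrt5)/2$. Let $D$ be the algebra of Hamilton quaternions over $K$, and let $\cI\subset D$ be the ring of icosians. This is a maximal order whose right ideals are all principal, and its elements of norm one form the binary icosahedral group (see \cite{Vi}). That group has order $120$, and its nontrivial normal subgroups all contain $-1$. Hence
\begin{equation}\label{eq:units}
\{\varepsilon\in\cI\mid\bar\varepsilon\varepsilon=1\}\longrightarrow\{\varepsilon\in\cI/\sqrt5\,\cI\mid\bar\varepsilon\varepsilon=1\}\cong\SL_2(\mathbb F_5)
\quad\text{is bijective.}
\end{equation}
Let $L$ be the free right $\cI$--module with basis $v,w,o$, equipped with the hermitian form (linear in the second variable) whose Gram matrix is
$$J:=\begin{pmatrix}1&\varphi&\varphi\\ \varphi&1&0\\ \varphi&0&1\end{pmatrix}.$$
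Put $L_1=v\cI+w\cI$ and $L_0=v\cI+o\cI$. Since $\det J=-\varphi^3$ and $1-\varphi^2=-\varphi$, the modules $L$, $L_1$, $L_0$ are unimodular. Their signatures are $(2,1)$, $(1,1)$, $(1,1)$ at the given real place of $K$. At the other place they are positive definite, so the form is anisotropic.

Let $\Gamma$ be the group of isometries of $L$ which are congruent to $1$ modulo $\sqrt5$. It is a cocompact lattice in $\Sp(2,1)$. It is torsion-free, because no root of unity other than $1$ is congruent to $1$ modulo $\sqrt5$. Let $H$ and $H_0$ be the subgroups of $\Gamma$ acting trivially on $L_1^\perp$ and on $L_0^\perp$ respectively. They are cocompact lattices in two copies of $\Sp(1,1)$, hence quasiconvex in $\Gamma$, and we shall see that $H\cap H_0=1$. We write $\gamma\mapsto\gamma'$ for an isomorphism of $\Gamma$ onto a second copy $\Gamma'$, and set
$$P:=\Gamma*_{H_0=H_0'}\Gamma'\qquad\qquad B:=\langle H,H'\rangle=H*H'\subset P.$$
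Exchanging the roles of $v$ and $w$ gives a second version of this construction, with the same $L_1$ and the same $H$.

\gap
Fix an integer $d\geq1$, and call a field \emph{small} if it has characteristic zero and transcendence degree less than $d$ over $\IQ$. All representations will be finite-dimensional. The second ingredient is a torsion-free hyperbolic group $R$, with subgroups $N\subseteq R_v$ and $R_w$, having the following properties. We construct it at the end of the note.
\begin{itemize}
\item[(R1)] The groups $N$ and $R_w$ are nontrivial and finitely generated, $N$ is normal in $R$, and $R_v\cap R_w=1$.
\item[(R2)] For $e\in\{v,w\}$ there are a real representation $Y_e$ of $R$, a vector $y_e\in Y_e$ and a linear form $\eta_e\in Y_e^*$, both fixed by $R_e$, such that $\eta_e(ry_e)=0$ if and only if $r\in R_e$.
\item[(R3)] A representation of $R$ over a small field which is trivial on $N$ is not injective on $R_w$.
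\end{itemize}
Choose finite generating sets $S_v$ of $N$ and $S_w$ of $R_w$, and put $S=S_v\cup S_w$. After discarding superfluous generators, $c_1c_2\neq1$ for all $c_1,c_2\in S$. Let $A=R*H$. For each $c\in S$ take a copy $B_c\subset P_c$ of the pair $B\subset P$, in the first version if $c\in S_v$ and in the second if $c\in S_w$. Identify $B_c$ with the subgroup $H*cHc^{-1}$ of $A$ by
$$h\longmapsto h\qquad\qquad h'\longmapsto chc^{-1}\qquad\qquad(h\in H).$$
Let $G$ be the group obtained by amalgamating every $P_c$ to $A$ along $B_c$. So $G$ is the fundamental group of a star-shaped tree of groups with centre $A$. Its vertex groups are torsion-free, hence so is $G$.

\gap
\begin{cla}
The group $G$ is hyperbolic and embeds in $\GL_n(\IR)$ for some $n$. If $k$ is a field of characteristic zero and of transcendence degree less than $d$, then $G$ does not embed in $\GL_m(k)$ for any $m$.
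\end{cla}

\gap
We begin with the last assertion. As in \cite{CST,TT}, we apply superrigidity to the lattices in $G$ and compare the results on the amalgamated subgroups. Let $k$ be a small field, which we embed in $\IC$, and let $\rho\colon G\to\GL_m(k)$ be a homomorphism.

Let $\mathbf U$ be the restriction of scalars from $K$ to $\IQ$ of the unitary group of $L\otimes\IQ$. It is semisimple and simply connected. By the superrigidity theorem of Corlette \cite{Co} and Gromov--Schoen \cite{GS}, every complex representation of $\Gamma$ agrees on a subgroup of finite index with an algebraic representation of $\mathbf U$ (see \cite[\S2]{BL} for this formulation). Let $\mathbf H$ and $\mathbf H_0$ be the subgroups of $\mathbf U$ acting trivially on $L_1^\perp$ and on $L_0^\perp$. By Borel's density theorem, subgroups of finite index in $H$ and $H_0$ are Zariski dense in $\mathbf H$ and $\mathbf H_0$.

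For $c\in S$, let $\theta_c$ and $\theta_c'$ be the algebraic representations attached to $\gamma\mapsto\rho(\gamma)$ and $\gamma\mapsto\rho(\gamma')$, where $\gamma$ and $\gamma'$ are taken in $P_c$. By density, the restriction $\theta$ of $\theta_c$ to $\mathbf H$ does not depend on $c$, and
$$\theta_c'=\theta_c\ \text{ on }\mathbf H_0\qquad\qquad\theta_c'=\rho(c)\,\theta\,\rho(c)^{-1}\ \text{ on }\mathbf H.$$
For $e\in\{v,w\}$ consider the reflection $\sigma_e\colon\xi\mapsto\xi-2e\langle e,\xi\rangle$. It is a point of $\mathbf H$, and for $c\in S_e$ it is also a point of $\mathbf H_0$. So $\theta(\sigma_e)$ commutes with $\rho(c)$ for all $c\in S_e$. In other words, $\theta(\sigma_v)$ commutes with $\rho(N)$ and $\theta(\sigma_w)$ commutes with $\rho(R_w)$.

Let $Z\subseteq\Mat(m,k)$ be the centraliser of $\rho(N)$. Conjugation makes $Z$ a representation of $R$ over $k$ which is trivial on $N$. By (R3), some $f\neq1$ in $R_w$ acts trivially on $Z$. As $\theta(\sigma_v)$ lies in $Z\otimes_k\IC$, the matrix $\rho(f)$ commutes with both $\theta(\sigma_v)$ and $\theta(\sigma_w)$. Now $\sigma_v\sigma_w$ is an isometry of $L_1$, and it has infinite order because $\langle v,w\rangle>1$. Some power $h\neq1$ of it therefore lies in a subgroup of finite index of $H$ on which $\theta=\rho$. Thus $\rho$ kills the commutator $[f,h]$, which is nontrivial in $R*H\subset G$.

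\gap
For the other two assertions we need some information on $\Gamma$. We state it for the first version of the construction. For $\gamma\in\Gamma$ define a matrix $m(\gamma)$ with entries in $\sqrt5\,\cI$ by
$$\gamma\xi=\xi+\sum_{e,e'\in\{v,w,o\}}e\,m_{ee'}(\gamma)\langle e',\xi\rangle.$$
If $e^\vee$ denotes the dual basis, then $m_{ee'}(\gamma)=\langle e^\vee,(\gamma-1)e'^\vee\rangle$. The matrix $m(\gamma^{-1})$ is the conjugate transpose of $m(\gamma)$, and
\begin{equation}\label{eq:mult}
m(\gamma_1\gamma_2)=m(\gamma_1)+m(\gamma_2)+m(\gamma_1)\,J\,m(\gamma_2).
\end{equation}
The row and column of index $o$ vanish for $\gamma\in H$, and those of index $w$ vanish for $\gamma\in H_0$. We prove four statements.
\begin{itemize}
\item[(a)] If $m_{oo}(\gamma)=0$ then $\gamma\in H$. If $m_{ww}(\gamma)=0$ then $\gamma\in H_0$.
\item[(b)] If $h\in H$ and $h\neq1$, then $m_{ee'}(h)\neq0$ for all $e,e'\in\{v,w\}$.
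\item[(c)] If $m_{ow}(\gamma)=0$ then $\gamma\in HH_0$. If $m_{wo}(\gamma)=0$ then $\gamma\in H_0H$.
\item[(d)] The groups $H$ and $H_0$ are malnormal in $\Gamma$, and $H$ meets every conjugate of $H_0$ trivially.
\end{itemize}

If $\langle\xi,(\gamma-1)\xi\rangle=0$, then $\gamma\xi-\xi$ is isotropic, hence zero. Taking $\xi=o^\vee$ and $\xi=w^\vee$ gives (a).

An element of $H$ which fixes a nonzero vector of $L_1$ lies in a compact subgroup of $\Sp(1,1)$, and so is trivial. Let $v^*,w^*$ be the dual basis of $L_1$, so that $m_{ee'}(h)=\langle e^*,(h-1)e'^*\rangle$. The argument for (a) now gives (b) for the diagonal entries. If $m_{wv}(h)=0$, then $hv^*=v^*+vq$ with $q\in\sqrt5\,\cI$. Comparing norms shows that $1+q$ has norm one. Hence $q=0$ by \eqref{eq:units}, and $h=1$. The entry $m_{vw}(h)$ is treated symmetrically.

For (c), suppose that $m_{ow}(\gamma)=0$. Then $\delta=\gamma w^\vee-w^\vee$ lies in $\sqrt5\,L_1$. The vectors $w^\vee$ and $\gamma w^\vee$ have the same component in $L_1^\perp$, so their components $w^*$ and $w_1=w^*+\delta$ in $L_1$ have the same norm. This norm is the unit $(1-\varphi^2)^{-1}$. Since right ideals of $\cI$ are principal, we obtain orthogonal decompositions
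$$L_1=v\cI\oplus w^*\cI=v_1\cI\oplus w_1\cI$$
for some vector $v_1$. The number $\langle v_1,v_1\rangle$ is a unit by unimodularity, and it is totally positive by comparison of signatures. So it is an even power of $\varphi$, and we may assume that it is $1$. From $w_1\equiv w^*$ we get $v_1\equiv v\varepsilon$ modulo $\sqrt5$, with $\bar\varepsilon\varepsilon\equiv1$. By \eqref{eq:units}, we can multiply $v_1$ by a unit of norm one to arrange that $v_1\equiv v$. Then $v\mapsto v_1$, $w^*\mapsto w_1$ defines an element $h\in H$ with $hw^\vee=\gamma w^\vee$, so that $h^{-1}\gamma\in H_0$. The second half of (c) follows by taking inverses.

Finally, let $h\neq1$ be in $H$. As $h$ fixes no nonzero vector of $L_1$, the image of $h-1$ spans $L_1\otimes\IQ$. The same holds for $H_0$ and $L_0$. If $\gamma^{-1}h\gamma\in H_0$, then $\gamma L_0=L_1$, which is impossible modulo $\sqrt5$. If $\gamma^{-1}h\gamma\in H$, then $\gamma$ preserves $L_1$. It then acts on $L_1^\perp=o^\vee\cI$, trivially by \eqref{eq:units}, and so $\gamma\in H$. The symmetry between $w$ and $o$ completes the proof of (d).

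\gap
Let us show that $G$ is hyperbolic. We use the combination theorem of Bestvina and Feighn \cite{BF} in the following form (see \cite{IK}). Suppose that a finite graph of hyperbolic groups has edge groups which are quasiconvex in the adjacent vertex groups, and that all sufficiently long segments of the Bass--Serre tree have trivial pointwise stabiliser. Then its fundamental group is hyperbolic. By (d), this applies to $P$. The free product $A$ is hyperbolic too, and normal forms show that $B_c$ is undistorted, hence quasiconvex, in $A$.

We check that $B$ is undistorted in $P$. Fix a finite generating set of $\Gamma$, and generate $P$ by its two copies. The quasiconvex subgroups $H$ and $H_0$ intersect trivially, so the Gromov products of elements of $H$ with elements of $H_0$ are bounded. It follows that $\operatorname{dist}(H_0,hH_0)\geq|h|-C$ for all $h\in H$ and some constant $C\geq 0$. For $h\neq1$ this distance is also at least $1$, so it is at least $|h|/(C+1)$. The same bound holds in $P$, because the folding map $P\to\Gamma$ does not increase distances. Let $b=h_1\cdots h_l$ be a reduced word in $H*H'$. The cosets $h_1\cdots h_iH_0$ are the consecutive edges of a geodesic in the tree of $P$, so a path from $1$ to $b$ in the Cayley graph meets them in order. Therefore $(C+1)|b|\geq\sum|h_i|$, as required.

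It remains to bound the segments fixed by an element $g\neq1$ of $G$. We show that $g$ cannot fix a segment of length three. Otherwise we may assume that the middle edge has stabiliser $B_c$, and that its ends have stabilisers $A$ and $P_c$.

At the first end we find $g\in B_c\cap aB_{c_1}a^{-1}$ with $a\in A$ and $c_1\in S$, where $c_1\neq c$ or $a\notin B_c$. Consider the tree of the free product $R*H$, whose edges are the elements of $A$. The edges $b$ and $bc$, for $b\in B_c$, form a $B_c$--invariant subtree. In this subtree the vertex $bR$ meets exactly the two edges $b$ and $bc$. If $g$ had an axis, it would lie both in this subtree and in the corresponding one for $aB_{c_1}a^{-1}$. Then $\{b,bc\}=\{ab_1,ab_1c_1\}$ for some $b\in B_c$ and $b_1\in B_{c_1}$. This forces either $cc_1=1$, or $c=c_1$ and $a\in B_c$, and both are excluded. So $g$ is elliptic, and hence is conjugate in $B_c$ into one of the two free factors. By symmetry in $P_c$, we may assume that $g\in H$.

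At the other end we find $p\in P_c\setminus B_c$ with $p^{-1}gp\in B_c$. This element is elliptic in the tree of $P_c$. After multiplying $p$ on the right by an element of $B_c$, we thus have $p^{-1}gp\in H\cup H'$. By (d), each of $g$ and $p^{-1}gp$ fixes exactly one vertex of that tree. Since $P_c$ preserves the two types of vertices, $p$ lies in $\Gamma$ and $p^{-1}gp$ lies in $H$. Then $p\in H$ by (d), a contradiction. So $G$ is hyperbolic.

\gap
We turn to linearity. We first define a representation of $G$ which need not be faithful, and then bend it. Notice that distinct translates of $y_e$ are never proportional: if $ry_e$ is a multiple of $y_e$, then $\eta_e(ry_e)=0$ and $r\in R_e$. The same is true of $\eta_e$. Replacing $Y_e$, $y_e$, $\eta_e$ by their tensor squares, we may assume that
\begin{equation}\label{eq:three}
\text{any three distinct translates of $y_e$, or of $\eta_e$, are linearly independent.}
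\end{equation}
Write $o_c$ for the vector $o$ belonging to $P_c$. Let $W$ be the real vector space with basis $v$, $w$ and the $o_c$. Give it the symmetric bilinear form with the products already prescribed, and with distinct $o_c$ orthogonal. Let $R$ act trivially on $W$. Let $Y_0$ be a second copy of $Y_v\oplus Y_w$, which is a faithful representation of $R$ by (R1) and (R2). Put
$$V=W\oplus Y_v\oplus Y_w\oplus Y_0.$$
Linear forms on a summand are extended by zero. With an indeterminate $s$, define vectors and linear forms
\begin{align*}
\tilde v&=v+y_v&\tilde w&=w+y_w&\tilde o_c&=o_c\\
\alpha_v&=\langle v,\cdot\rangle+s\,\eta_v&\alpha_w&=\langle w,\cdot\rangle+s^2\eta_w&\alpha_{o_c}&=\langle o_c,\cdot\rangle.
\end{align*}
We regard them as columns and rows over the ring $\IH[s]$, where $\IH=D\otimes_K\IR$. This ring has no zero divisors.

Fix $c\in S$, and let $e,e'$ range over $\{v,w,o_c\}$. For $r\in R$, the matrix $M(r)$ with entries $\alpha_e(r\tilde e')$ is
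$$M(r)=J+s\,\eta_v(ry_v)\,E_{vv}+s^2\eta_w(ry_w)\,E_{ww}.$$
Here $J$ is the Gram matrix for $P_c$, and $E_{vv}$, $E_{ww}$ are matrix units. For $\gamma,\gamma'$ in $P_c$ we set
$$\rho(\gamma)=1+\sum_{e,e'}\tilde e\,m_{ee'}(\gamma)\,\alpha_{e'}\qquad\qquad\rho(\gamma')=c\,\rho(\gamma)\,c^{-1}.$$
These are homomorphisms by \eqref{eq:mult}, because $M(1)=J$. They agree on $H_0$, because $c\in S_e$ fixes $\tilde e$, $\alpha_e$, $\tilde o_c$ and $\alpha_{o_c}$. The restriction of $\rho$ to $H$ does not depend on $c$. Together with the action of $R$, we have therefore defined a representation $\rho$ of $G$ on $V\otimes\IH[s]$.

\gap
Keep $c$ fixed. Call $(\mu,u)\in V^*\times V$ a \emph{test pair} if
$$\mu(\tilde e)=\mu(c\tilde e)=0\qquad\text{and}\qquad\alpha_e(u)=\alpha_e(c^{-1}u)=0\qquad\text{for }e\in\{v,w\}.$$
Test pairs form a real vector space, and they are fixed by $B_c$. Our aim is to prove that
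\begin{equation}\label{eq:test}
\begin{gathered}
\text{for every }g\in(A\cup P_c)\setminus B_c\text{ there is a test pair}\\
\text{with }\mu\big((\rho(g)-1)u\big)\neq0.
\end{gathered}
\end{equation}
This quantity depends only on the double coset $B_cgB_c$.

We shall use the following expansion. Suppose that $\rho(g)$ is the product of the matrices $r_i\rho(\gamma_i)r_i^{-1}$ for $i=1,\dots,l$, where $\gamma_i\in\Gamma$, $r_i\in R$ and $r_i\neq r_{i+1}$. Let $\mu_i$ be the row with entries $\mu(r_i\tilde e)$, and let $u_i$ be the column with entries $\alpha_e(r_i^{-1}u)$. Then $\mu((\rho(g)-1)u)$ equals
\begin{equation}\label{eq:expand}
\sum_{i_1<\dots<i_j}\mu_{i_1}\,m(\gamma_{i_1})\,M(r_{i_1}^{-1}r_{i_2})\,m(\gamma_{i_2})\cdots M(r_{i_{j-1}}^{-1}r_{i_j})\,m(\gamma_{i_j})\,u_{i_j},
\end{equation}
summed over the nonempty subsets of $\{1,\dots,l\}$. If $r\notin R_w$, then $M(r)$ has degree $2$ in $s$, and its leading coefficient is a nonzero real multiple of $E_{ww}$. If $r\in R_w$ and $r\neq1$, then $M(r)$ has degree $1$, and its leading coefficient is a nonzero real multiple of $E_{vv}$. In particular $\deg M(rr')\leq\max(\deg M(r),\deg M(r'))$. So the sum of the degrees of the factors $M$ is strictly larger for the full set $\{1,\dots,l\}$ than for any proper subset.

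We prove \eqref{eq:test} for $c\in S_v$. For $c\in S_w$ one exchanges $v$ and $w$ in the next two paragraphs.

Let first $g\in P_c\setminus B_c$, and assume that $g$ has the least number of syllables in its double coset. Take $u=o^\vee$ and $\mu=\langle o^\vee,\cdot\rangle$, with $o^\vee$ computed in the span of $v,w,o=o_c$. Then every $\mu_i$ and every $u_i$ is the coordinate vector of index $o$. If $g=\gamma$ or $g=\gamma'$ with $\gamma\in\Gamma$, then \eqref{eq:expand} equals $m_{oo}(\gamma)$, which is nonzero by (a). Otherwise $g$ has $l\geq2$ syllables, the $r_i$ are alternately $1$ and $c$, and $\gamma_i\notin H_0$. By minimality, $\gamma_1\notin HH_0$ and $\gamma_l\notin H_0H$. The coefficient of $s^{2(l-1)}$ in \eqref{eq:expand} is a nonzero real multiple of
$$m_{ow}(\gamma_1)\,m_{ww}(\gamma_2)\cdots m_{ww}(\gamma_{l-1})\,m_{wo}(\gamma_l),$$
and this is nonzero by (a) and (c).

Now let $g\in A\setminus B_c$. If $g$ has nontrivial image under the projection $A\to R$, a suitable test pair exists in $Y_0^*\times Y_0$. The kernel of this projection is the free product of the groups $rHr^{-1}$ for $r\in R$. So in the remaining case \eqref{eq:expand} applies with $\gamma_i\in H\setminus\{1\}$. Changing $g$ within its double coset, we may assume that $r_1,r_l\notin\{1,c\}$. There is then $e\in\{v,w\}$ with $r_1\notin R_e\cup cR_e$: take $e=v$ if $r_1\notin R_v$, and otherwise take $e=w$ and use $R_v\cap R_w=1$. By \eqref{eq:three}, some $\mu\in Y_e^*$ vanishes on $y_e$ and $cy_e$, but not on $r_1y_e$. In the same way we find $e'\in\{v,w\}$ and $u\in Y_{e'}$ with $\eta_{e'}(u)=\eta_{e'}(c^{-1}u)=0$ and $\eta_{e'}(r_l^{-1}u)\neq0$. This is a test pair. The rows $\mu_i$ are real multiples of the coordinate vector of index $e$. Up to a common power of $s$, the columns $u_i$ are real multiples of the coordinate vector of index $e'$. Moreover $\mu_1$ and $u_l$ are nonzero. The coefficient of the highest possible power of $s$ in \eqref{eq:expand} is thus a nonzero real multiple of a product of entries of the $m(\gamma_i)$ with indices in $\{v,w\}$. By (b) it is nonzero, and \eqref{eq:test} is proved.

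It follows that $\rho$ is faithful on $A$. Indeed, the kernel of $\rho|_A$ is normal in $A$ and contained in $B_c$, while $B_c\cap rB_cr^{-1}=1$ for $r\in R\setminus\{1,c,c^{-1}\}$.

\gap
We now bend $\rho$ with a new indeterminate, following the method of Shalen \cite{Sh} (compare \cite{TT,DT}). A real vector space is not a countable union of proper algebraic subsets. So for each $c$ one test pair $(\mu_c,u_c)$ satisfies \eqref{eq:test} for all $g$ at once. Add to $V$ a trivial representation with basis $(\epsilon_c)_{c\in S}$, and replace $u_c$ by $u_c+\epsilon_c$. We are free to choose the real numbers $\mu_c(\epsilon_{c_1})$. We choose them so that $\mu_c(u_c)=0$, and so that the second of the following conditions holds. The first is then \eqref{eq:test}.
\begin{equation}\label{eq:ping}
\begin{aligned}
\mu_c(\rho(g)u_c)&\neq0&&\text{for all }g\in(A\cup P_c)\setminus B_c\\
\mu_c(\rho(a)u_{c_1})&\neq0&&\text{for all }a\in A\text{ and }c_1\neq c
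\end{aligned}
\end{equation}
The transvection $\beta_c=1+x\,u_c\mu_c$ commutes with $\rho(B_c)$. Hence there is a representation $\rho_x$ of $G$ over $\IH[s,x]$ which equals $\rho$ on $A$ and $\beta_c\rho\beta_c^{-1}$ on $P_c$. For $p\in P_c\setminus B_c$, the matrix $\rho_x(p)$ has degree $2$ in $x$, with leading coefficient $-u_c\,\mu_c(\rho(p)u_c)\,\mu_c$.

An element $g\in G\setminus A$ can be written as $a_0p_1a_1\cdots p_la_l$ with $l\geq1$, $a_i\in A$ and $p_i\in P_{c_i}\setminus B_{c_i}$, where $a_i\notin B_{c_i}$ whenever $c_i=c_{i+1}$. The coefficient of $x^{2l}$ in $\rho_x(g)$ is $\pm\rho(a_0)u_{c_1}\,q\,\mu_{c_l}\rho(a_l)$, where $q$ is a product of scalars occurring in \eqref{eq:ping}. This coefficient is nonzero, so $\rho_x$ is faithful. Only a finitely generated subfield of $\IR$ is involved in $\rho_x$. Substituting for $s$ and $x$ real numbers algebraically independent over it, and writing quaternions as real matrices, we embed $G$ in some $\GL_n(\IR)$.

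\gap
The Claim now depends only on the existence of $R$. Let $\Lambda=\IZ[t_1^{\pm1},\dots,t_d^{\pm1}]$ be the group ring of $\IZ^d$. The \emph{trace} of an element of $\Lambda$ is its constant coefficient. Put $\cO=\Lambda[z]$, and write $\EL_\nu(\cO)$ for the group generated by the elementary $\nu\times\nu$ matrices. We first construct, for some $\nu\geq4$, a nonabelian free group $F\subset\EL_\nu(\cO)$ of finite rank such that
\begin{equation}\label{eq:cong}
F\longrightarrow\GL_\nu(\cO/a\cO)\quad\text{is not injective, for every $a\in\Lambda$ of trace one.}
\end{equation}

For $1\leq i\leq d$ and $\epsilon=\pm1$, let $\Lambda_{i\epsilon}$ be the subring generated by $t_i^\epsilon$ and the $t_j^{\pm1}$ with $j\neq i$. The elements of trace zero form the sum of the groups $t_i^\epsilon\Lambda_{i\epsilon}$. Consider the group of affine maps generated by
$$(p,q)\mapsto(p+1,q)\qquad(p,q)\mapsto(p,p+q)\qquad(p,q)\mapsto(p+tq,q),$$
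where $t$ runs through the generators of $\Lambda_{i\epsilon}$. If this group contains the translation by $(p,0)$, then by conjugation it contains those by $(0,p)$ and $(tp,0)$. So the orbit of the origin is $\Lambda_{i\epsilon}^2$. The direct product of these $2d$ groups acts affinely on $\Lambda^{4d}$, hence linearly on $\Lambda^{4d+1}$, with generators acting by elementary matrices. On the orbit of the origin, the values of the function $1+\sum t_i^\epsilon p_{i\epsilon}$ are exactly the elements of trace one.

Let $F_1$ be a free group of finite rank mapping onto this product. We have obtained a matrix coefficient $\chi\colon F_1\to\Lambda$ whose values are exactly the elements of trace one. In particular $\chi$ never vanishes. Realise $F_1$ also as a Schottky subgroup of $\SL_2(\IZ)$. Then $\tr(g)-2$ is a matrix coefficient of the representation $\Mat(2,\IZ)\oplus\IZ$, and it vanishes only for $g=1$. Take the tensor product of the two representations and add one trivial coordinate. This gives a homomorphism $F_1\to\EL_\nu(\Lambda)$, a column $u$ and a row $\lambda$, both with last entry zero, such that
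$$\lambda gu=\chi(g)(\tr(g)-2)\qquad\text{for all }g\in F_1.$$
So $\lambda gu=0$ if and only if $g=1$, and $F_1$ embeds in $\EL_\nu(\Lambda)$. Put $\tau=1+z\,u\lambda$. If $e_\nu$ is the last basis column, then $\tau$ is the commutator of $1+z\,ue_\nu^{\mathsf T}$ and $1+e_\nu\lambda$, so it lies in $\EL_\nu(\cO)$. In a reduced word $g_0\tau^{n_1}g_1\cdots\tau^{n_l}g_l$ with $l\geq1$, the coefficient of $z^l$ is
$$n_1\cdots n_l\,(\lambda g_1u)\cdots(\lambda g_{l-1}u)\;g_0u\,\lambda g_l\neq0.$$
Hence $F=\langle F_1,\tau\rangle$ is the free group $F_1*\IZ$.

Given $a$ of trace one, choose $g\neq1$ in $F_1$ with $\chi(g)\in a\Lambda$. The matrices $X=\tau-1$ and $X_1=g\tau g^{-1}-1$ satisfy $X^2=X_1^2=0$, and $XX_1\equiv0$ modulo $a$. So every product of three of them vanishes modulo $a$. The nontrivial element $[\tau,[\tau,g\tau g^{-1}]]$ of $F$ is therefore congruent to $1$, which proves \eqref{eq:cong}.

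\gap
Let $Q$ be the Steinberg group $\St_\nu(\cO)$, with its usual generators $x_{ij}(a)$. We use two facts about commutative rings $\mathcal A$, valid for $\nu\geq4$. The group $\St_\nu(\mathcal A)$ is finitely presented if $\mathcal A$ is finitely generated \cite{RS,KM}. The kernel of $\St_\nu(\mathcal A)\to\EL_\nu(\mathcal A)$ is always central \cite{vdK}. Let us show that
\begin{equation}\label{eq:trace}
\begin{gathered}
\text{every representation $\pi$ of $Q$ over a small field $k$ factors}\\
\text{through $\St_\nu(\cO/a\cO)$ for some $a\in\Lambda$ of trace one.}
\end{gathered}
\end{equation}
For $a\in\Lambda$ put $\psi(a)=\pi(x_{12}(a))$. By the Steinberg relations, it suffices to find $a$ of trace one with $\psi(a)=1$. The images $T_i$ of the standard diagonal elements $h_{13}(t_i)$ satisfy $T_i\psi(a)T_i^{-1}=\psi(t_ia)$. Multiplication by $t_1$ therefore permutes the finitely many characters of the additive group $\Lambda$ which occur in $\psi$ over $\bar k$. Choose $j\geq1$ such that $t_1^j$ fixes all of them. Then $\psi((1-t_1^j)a)$ is unipotent for every $a$, and
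$$\ell(a)=\log\psi\big((1-t_1^j)a\big)$$
is additive in $a$. Conjugation by $T_i$ sends $\ell(a)$ to $\ell(t_ia)$, so we obtain $d$ commuting operators on the $k$--span of $\ell(\Lambda)$. As $k$ is small, each of their joint eigenvalues in $\bar k^d$ is a zero of a nonzero polynomial over $\IZ$. A power of the product of these polynomials annihilates the operators. Dividing it by its content, we find a primitive polynomial $b$ with $\ell(b\Lambda)=0$.

Write $(1-t_1^j)b=\sum b_It^I$, where $I$ runs through finitely many multi-indices. By Gauss's lemma the $b_I$ have greatest common divisor $1$, so $\sum a_Ib_I=1$ for suitable integers $a_I$. The element
$$a=\Big(\sum b_It^I\Big)\Big(\sum a_It^{-I}\Big)$$
has trace one and satisfies $\psi(a)=1$. This proves \eqref{eq:trace}. Thus $\psi$ cannot distinguish $1$ from an element of trace zero. Jossen and Perucca \cite{JP} use coprime coefficients in the same way, for integer matrices acting on reductions of points of an elliptic curve.

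\gap
We apply the construction of Rips \cite{Ri} to $Q$. It gives a torsion-free, finitely presented $C'(1/6)$ group $R$, and a nontrivial finitely generated normal subgroup $N$ with $R/N=Q$. In particular $R$ is hyperbolic and nonelementary. Let $R_v$ be the kernel of $R\to\EL_\nu(\cO)$.

Next we lift $F$ to a quasiconvex subgroup of $R$. Let $r_1,\dots,r_l\in R$ lift a basis of $F$. The infinite normal subgroup $N$ is nonelementary. So we can choose $g_i,h_i\in N$ of infinite order whose attracting and repelling points in $\partial R$ satisfy $r_ih_i^+\neq g_i^-$, with the $2l$ points $g_i^+,h_i^-$ all distinct. Put $f_i=g_i^jr_ih_i^j$. As $j\to\infty$, the elements $f_i$ tend to $g_i^+$ and their inverses tend to $h_i^-$. Thus the lengths of the $f_i^{\pm1}$ tend to infinity, while their pairwise Gromov products stay bounded. For large $j$, the local-to-global principle for quasigeodesics shows that the $f_i$ generate a quasiconvex subgroup $R_w$. It maps isomorphically onto $F$, so (R1) holds.

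To check (R3), take a representation of $R/N$ over a small field, and let $a$ be as in \eqref{eq:trace}. By \eqref{eq:cong}, some $f\neq1$ in $R_w$ has trivial image in $\EL_\nu(\cO/a\cO)$, and hence central image in $\St_\nu(\cO/a\cO)$. Choose an element of the free group $R_w$ which does not commute with $f$. Their commutator is a nontrivial element of $R_w$ in the kernel of the representation.

\gap
Only (R2) is left. For $e\in\{v,w\}$ it suffices to find a real representation of $R$, with a vector $y$ and a linear form $\eta$ fixed by $R_e$, such that $\eta(ry)\neq\eta(y)$ for $r\notin R_e$. One then subtracts the constant $\eta(y)$ by adding a trivial coordinate. For $e=v$, embed $\cO$ in $\IR$, and choose $y$ and $\eta$ in $\IR^\nu$ and its dual, outside countably many proper algebraic subsets. For $e=w$, we shall find an orthogonal representation and a vector $y$ with stabiliser $R_w$. The scalar product with $y$ then serves as $\eta$.

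By the theorems of Wise \cite{Wi} and Agol \cite{Ag}, a subgroup $R_0$ of finite index in $R$ is the fundamental group of a compact special cube complex. By Haglund and Wise \cite{HW}, such a hyperbolic group embeds in a right-angled Coxeter group, and each of its quasiconvex subgroups is a retract of a subgroup of finite index. So there is a retraction $\varpi\colon R_1\to R_w\cap R_0$, with $R_1$ of finite index in $R_0$.

As observed by Agol \cite{Ag2}, right-angled Coxeter groups embed in compact orthogonal groups. Indeed, replace the entries $-1$ of the Tits form by $-t$. The reflection representation is polynomial in $t$ and faithful for $t=1$. It is therefore faithful for transcendental $t$, and the form is positive definite for $t$ near $0$. We thus have an embedding $\iota\colon R_1\to\mathrm O(n)$ for some $n$.

Let $r\in R_1$ act on $\Mat(n,\IR)$ by $X\mapsto\iota(r)X\iota(\varpi(r))^{-1}$. This action is orthogonal, and the stabiliser of the identity matrix is $R_w\cap R_0$. In the induced representation of $R$, the same vector has the same stabiliser. Let $\overline R$ and $\overline{R_w}$ be the closures of the images of $R$ and $R_w$ in the orthogonal group of the induced representation. Since $R_w\cap R_0$ has finite index in $R_w$, the preimage of $\overline{R_w}$ in $R$ is $R_w$. Every closed subgroup of a compact Lie group is the stabiliser of a vector in an orthogonal representation. Applied to $\overline{R_w}\subset\overline R$, this provides the vector $y$, and the proof of the Claim is complete.

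\end{document}
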